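\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prob}[Thm]{Problem}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\GC{\mathcal{GC}}
\def\Diff{\mathrm{Diff}}
\def\BD{B\mathrm{Diff}^{\mathrm{fr}}}
\def\vol{\mathrm{vol}}
\def\cut{\mathrm{cut}}
\def\val{\mathrm{val}}
\def\im{\mathrm{Im}\,}
\def\Hom{\mathrm{Hom}}
\def\inn{\mathrm{int}\,}
\def\ve{\varepsilon}

\begin{document}
\title[Kontsevich's classes for graphs of arbitrary valence]{On Kontsevich's characteristic classes for graphs of arbitrary valence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich associated characteristic classes of framed homology sphere bundles with the cohomology of a complex of graphs. Watanabe showed that the classes of trivalent graphs are non-trivial. We prove that all the classes are non-trivial, for every framed homology sphere of dimension $m\geq 5$. More precisely, they map the real homotopy groups of the classifying space onto the whole of graph homology. As a corollary, the rational homotopy groups of $\mathrm{Diff}(D^m\mbox{ rel }\partial)$ grow faster than exponentially. The case $m=4$ remains open.
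\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Kontsevich \cite{Kon} attached to each cohomology class of a graph complex $\GC_m$ a characteristic class of smooth framed bundles whose fiber is an $m$-dimensional homology sphere. The vertices of the graphs have valence at least three, and the \emph{excess} of a graph measures how far it is from being trivalent. The basic question is which of these classes are non-zero.

For trivalent graphs the answer is due to Watanabe. He proved by clasper surgery in \cite[Theorem~4.1]{W1} that for $m=7$ the trivalent classes are linearly independent on homotopy groups. He later extended this to odd $m\geq5$ \cite{W2} and to even $m\geq 4$ \cite{W3}. For higher valence, the closest result is that of Botvinnik and Watanabe \cite{BW}. For even $m\geq 2\mu^2+8\mu+10$ they realize the graphs of excess at most $\mu$ by chains of disk bundles, and they announce that Kontsevich's classes detect the resulting homology in excess below $\mu$. In each fixed dimension this covers a bounded range of excess. The computations of \cite{KRW,KrRW} give the rational homotopy groups of $\Diff(D^m\mbox{ rel }\partial)$ in low degrees and, for even $m$, outside certain bands of degrees. Graph homology is expected to appear inside the bands \cite{RW}.

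In this paper we remove the restrictions on excess and parity. For every $m\geq5$, every framed homology $m$-sphere $\Sigma$ and every $j$, we show that Kontsevich's classes give a surjection
\[ \pi_j\BD(\Sigma^\bullet)\otimes\R\longrightarrow H_j(\GC_m) \]
(Theorem~\ref{thm:main}). In particular, this settles the question in the dimensions $5$ and $7$ studied in \cite{W1}. The argument does not reach $m=4$.

We do not construct a cycle for each graph. Instead, we define integrals of graphs with hairs on bundles of handlebodies, in a way that is strictly natural for a poset of handlebodies inside a connected sum of products of two spheres. We then argue by induction on the degree. Trees are realized by Borromean families. A class with loops becomes zero in the graph complex of the ambient manifold, and this lets us express it through classes with more hairs. Finally, surjectivity in one degree implies injectivity on the relative homotopy groups in that degree, because the dimensions of these groups are known from the theorem of Fresse, Turchin and Willwacher on string links \cite{FTW}. This injectivity is what the next step needs.

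Several ideas are borrowed. Integrals of decorated graphs on general manifolds are due to Campos and Willwacher \cite{CW}; see \cite{Pr} for bundles. Localizing an integral by a normalized propagator and a degree count goes back to \cite{KT,Les,W1}. The stable vanishing of graph classes in $\#\,S^n\times S^n$, and the two-colored graphs behind it, come from Felder, Naef and Willwacher \cite{FNW}. The poset is modelled on the cubes of embedding calculus \cite{GW}. The strategy of studying disks by adding many handles is the one used in \cite{KRW,KrRW}.

We recall the classes in \S\ref{s:classes}, state and prove the theorem in \S\ref{s:main}, and list some open problems in \S\ref{s:further}. Two technical statements are proved in the appendices.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The graph complex and its characteristic classes}\label{s:classes}

Coefficients are real unless stated otherwise. We fix $m\geq5$ and put
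\[ p=\lfloor (m-1)/2\rfloor,\qquad q=m-1-p. \]
Thus $2\leq p\leq q\leq p+1$. We have $3p\geq m$, with equality only for $m=6$. The exchange of two factors is denoted by $\iota$, and we call $\beta$ \emph{symmetric} if $\iota\beta=(-1)^m\beta$.

\subsection{Graphs with hairs}\label{ss:graphs}
Let $\A$ be a finite-dimensional cochain complex in degrees $\geq p$, and let $\Delta\in\A\otimes\A$ be a symmetric cocycle of degree $m$. Our graphs have at least one vertex. They may have loops, multiple edges, and \emph{hairs}, which are unpaired half-edges labelled linearly by $\A$. Each vertex has valence at least three, counting hairs. A vertex has degree $-m$, an edge has degree $m-1$, and a hair has the degree of its label. Signs follow the Koszul rule, and reversing an edge gives the sign $(-1)^m$.

Let $G=G(\A,\Delta)$ be the span of the connected graphs. The free graded commutative algebra $\Lambda G$ is spanned by possibly disconnected graphs. It has the differential
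\[ D=d_{\A}+\delta+\cut_\Delta. \]
Here $\delta$ is the sum over contractions of a non-loop edge, and $\cut_\Delta$ is the sum over replacements of an edge by two hairs labelled by $\Delta$. Discarding the cuts that disconnect a graph makes $G$ a cochain complex. We write $G_*$ for its dual and $H_*(\A,\Delta)$ for the homology of $G_*$.

Kontsevich's complex $\GC_m$ is the case $\A=0$, and $H_*(\GC_m)$ means $H_*(0,0)$. Setting the graphs with a loop edge to zero does not change this homology \cite[Proposition~3.4]{Wi}.

A connected graph with first Betti number (\emph{loop order}) $\ell$, with $V$ vertices and with $n$ hairs has \emph{weight} and \emph{excess}
\[ w=\sum_v(\val(v)-2)=2\ell-2+n,\qquad e=\sum_v(\val(v)-3)=w-V. \]
The differential preserves weight. If the labels are $\alpha_1,\dots,\alpha_n$, the degree of the graph is
\begin{equation}\label{eq:degree}
 \frac{m-3}{2}\,w+e+\sum_i\Bigl(\deg\alpha_i-\frac{m-1}{2}\Bigr)\ \geq\ w-1.
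\end{equation}
It is positive, except for a trivalent vertex with three labels of degree $2$ when $m=6$. We use two formal properties.
\begin{itemize}
\item[(G1)] A quasi-isomorphism of label complexes that preserves $\Delta$ induces a quasi-isomorphism of graph complexes. To see this, filter by the number of edges.
\item[(G2)] If $\Delta=\Delta'+d\beta$ with $\beta$ symmetric, then $\exp(-\cut_\beta)$ is an isomorphism $\Lambda G(\A,\Delta')\to\Lambda G(\A,\Delta)$. Indeed, $\cut_\beta$ commutes with $\delta$ and with the other cuts, and $[d_\A,\cut_\beta]=\cut_{d\beta}$. On $G_*$ this isomorphism is the identity plus terms that lower $n$ and raise $\ell$.
\end{itemize}

\subsection{Configuration space integrals}\label{ss:integrals}
For a manifold $M$, let $C_n(M)$ be the Fulton--MacPherson compactification along the diagonals. The diagonal face of $C_2(M)$ is the sphere bundle of $TM$. A framing $\tau$ maps this face to $S^{m-1}$, and $\vol_\tau$ denotes the pullback of the invariant unit volume form.

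Call a form on $C_2(M)$ \emph{basic} if its restriction to the diagonal face is pulled back from $M$. Basic forms compute the cohomology of $M\times M$, with or without compact supports; apply the five lemma to restriction to the diagonal. A form \emph{has the singularity $\tau$} if it is symmetric of degree $m-1$ and restricts on the diagonal face to $\vol_\tau+\theta$, with $\theta$ pulled back from $M$.

Given such a form, place it on every non-loop edge of a graph and place $\theta$ on every loop. Then integrate over the positions of the vertices. In Stokes' formula the two-point faces give $\delta$. The faces where $k\geq3$ points collide give zero by Kontsevich's vanishing lemma \cite{Kon}. That lemma says that a product of pullbacks of the volume form under the maps $(x_i-x_j)/|x_i-x_j|$ has integral zero over the configurations of $k\geq3$ points in $\R^m$ modulo translations and dilations.

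\subsection{The classes}\label{ss:kclasses}
Let $\Sigma$ be a smooth homology $m$-sphere. Let $\Sigma^\bullet$ be the complement of an open disk, with a framing that is Euclidean near the boundary. For a framed manifold $Y$, write $\BD(Y)$ for the base component of the classifying space of vertically framed $Y$-bundles that are standard near the boundary. For open $Y$ this means standard outside a compact set.

Attach a Euclidean end to $\Sigma^\bullet$, and compactify the configuration spaces also at infinity, as in \cite{Kon,W1}. A \emph{propagator} for a framed $\Sigma^\bullet$-bundle is a closed form on the associated $C_2$-bundle that has the singularity of the framing and equals the Gauss form on the faces at infinity. The integrals give a cochain map from $\GC_m$ to the forms on the base.

The difference of two propagators is basic and vanishes at infinity. The fiberwise cohomology of such forms lies in degree $2m$, so the difference is exact among them. By Stokes' theorem the resulting map
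\[ \zeta: H^*(\GC_m)\to H^*(\BD(\Sigma^\bullet);\R) \]
is therefore independent of the propagator. Taking $\theta=0$ gives Kontsevich's original definition.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-triviality of the classes}\label{s:main}

This section is devoted to the following theorem.

\begin{Thm}\label{thm:main}
Let $m\geq5$ and let $\Sigma$ be a framed homology $m$-sphere as in \S\ref{ss:kclasses}. For every $j\geq1$, evaluation of Kontsevich's classes is a surjection
\[ \pi_j\BD(\Sigma^\bullet)\otimes\R\longrightarrow H_j(\GC_m). \]
It is already surjective on the bundles supported in a ball in $\Sigma^\bullet$.
\end{Thm}

\begin{Cor}
The map $\zeta$ extends to an injection of the free graded commutative algebra on $H^*(\GC_m)$ into $H^*(\BD(\Sigma^\bullet);\R)$.
\end{Cor}
\begin{proof}
Pull back to the H-space $\BD(D^m)$, which is rationally a product of Eilenberg--MacLane spaces. Finitely many linearly independent graph classes are linearly independent on the homotopy groups of a finite subproduct. Hence they are algebraically independent there.
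\end{proof}

\begin{Cor}\label{cor:growth}
Let $m\geq5$ and $b_j=\dim\pi_{j-1}\Diff(D^m\mbox{ rel }\partial)\otimes\Q$.
\begin{enumerate}
\item $b_j\geq\dim H_j(\GC_m)$ for all $j>m-3$.
\item If $0<C<(2\pi e)^{-1}$, then $\sum_{j\leq(m-2)\ell}b_j>(C\ell)^{\ell/2}$ for all large $\ell$.
\item For even $m$, $b_{(m-2)\ell-m}$ is at least the dimension of the weight $\ell$ part of the free Lie algebra on generators of weights $3,5,7,\dots$.
\end{enumerate}
\end{Cor}
\begin{proof}
Since $\pi_{j+m}SO(m)\otimes\Q=0$ for $j>m-3$, forgetting the framing is rationally injective on $\pi_j$. This gives (1). By \eqref{eq:degree} and Lemma~\ref{lem:excess} below, the homology of loop order $\ell$ lies in degrees between $(m-3)(\ell-1)$ and $(m-2)\ell$. Borinsky \cite{Bo} proved, for both parities of $m$, that its dimension exceeds $(C\ell)^{\ell/2}$ for large $\ell$. This gives (2). For even $m$, the part of excess $\ell-3$ has the dimension of the weight $\ell$ part of $\mathfrak{grt}_1$ \cite{Wi}, and $\mathfrak{grt}_1$ contains the stated free Lie algebra \cite{Br}.
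\end{proof}

For example, the five-spoked wheel gives $\pi_{4m-10}B\Diff(D^m\mbox{ rel }\partial)\otimes\Q\neq0$ for all even $m\geq6$. In \cite{BW} this is stated for even $m\geq34$.

\subsection{Two vanishing lemmas for graph homology}

Bounds like the next one are known; see \cite{Wi,CGP} for even $m$. We give a proof that covers both parities.

\begin{Lem}\label{lem:excess}
Suppose that $d_\A=0$ and $\Delta=0$. In loop order $\ell$, the cohomology of $G$ is concentrated in excess at most $\max(\ell-1,0)$.
\end{Lem}
\begin{proof}
It suffices to treat the complexes $G_{\ell,n}$ of graphs with $n$ numbered hairs, since $G$ is built from their coinvariants. For $\ell=0$ the claim is the Koszul property of the commutative operad \cite{GK}.

Let $\ell,n\geq1$. Let $K_{\ell,n}$ be the complex of connected graphs of loop order $\ell$ with $n-1$ numbered hairs and one special vertex $o$ of arbitrary valence. Its differential contracts all non-loop edges. Contracting the edge at $o$ is a bijection from the graphs where $o$ is univalent to the remaining graphs. So $K_{\ell,n}$ is acyclic.

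Removing $o$ splits a graph into pieces, where a hair or a loop at $o$ counts as a piece. Contraction does not decrease the number of pieces. Let $K'_{\ell,n}$ be the quotient complex of graphs with one piece. The graded quotients with several pieces are coinvariants of tensor products of complexes $K'$. In each product some factor has positive loop order and a smaller value of $\ell+n$. By induction on $\ell+n$, the complex $K'_{\ell,n}$ is acyclic for $\ell\geq1$.

Filter $K'_{\ell,n}$ by the valence $k$ of $o$. The quotient for $k=1$ is $G_{\ell,n}$. For $2\leq k\leq\ell+1$ we get coinvariants of $G_{\ell-k+1,n+k-1}$. The only exception is a single loop at $o$; it occurs for $\ell=n=1$, where the claim is trivial. Thus a non-zero class of $G_{\ell,n}$ with $V$ vertices and excess $e$ forces a non-zero class with $V-1$ vertices in some $G_{\ell-k+1,n+k-1}$. The latter class has excess $e-k+2$. By induction on $\ell$,
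\[ e\leq k-2+\max(\ell-k,0)\leq\ell-1. \]

For $n=0$ we have $\ell\geq2$, and we use the transfer (compare \cite{CGP}). Adding a hair at a vertex $v$ with coefficient $\val(v)-2$, and summing over $v$, is a chain map $G_{\ell,0}\to G_{\ell,1}$. In the other direction, delete the hair if its vertex has valence at least four, and send the other graphs to zero. This is a chain map because the two contractions next to a trivalent vertex with a hair cancel. The composite is multiplication by $2\ell-2$. The first map raises excess by one, so the claim follows.
\end{proof}

\begin{Lem}\label{lem:die}
Let $d_\A=0$. Let $\A'$ be obtained by adding cocycles $a_k,b_k$ ($1\leq k\leq r$) of degrees $p$ and $q+1$, and let $\Delta'$ be the sum of the terms $a_k\otimes b_k+(-1)^m\iota(a_k\otimes b_k)$. Then the map $H_*(\A,0)\to H_*(\A',\Delta')$ induced by the projection $\A'\to\A$ vanishes in the loop orders $1\leq\ell\leq r$.
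\end{Lem}
\begin{proof}
Fix $\ell$ and a multiset of basis elements of $\A$ as labels. Let $G'$ be the corresponding summand of $G(\A,0)$, and let $t$ be the degree of its trivalent graphs. By Lemma~\ref{lem:excess}, $H^i(G')=0$ for $i\geq t+\ell$.

Let $B$ be spanned by the same graphs with some edges dashed, subject to the condition that deleting the dashed edges leaves a connected graph. A dashed edge has degree $m$ and reversal sign $(-1)^m$. The differential contracts a solid edge or makes a solid edge dashed. Filter $B$ by the number of vertices. For a fixed underlying graph we obtain the augmented cochain complex of the independence complex of its cographic matroid. This matroid has rank $\ell$, and its independence complex is shellable \cite{Bj}. So cohomology occurs only with $\ell$ dashed edges, and $H^i(B)=0$ for $i<t+\ell$.

It remains to factor the projection $G(\A',\Delta')\to G'$ through $B$. Suppose that a graph has exactly one hair $a_k$ and one hair $b_k$ for each of $s$ indices $k$, and no other new labels. Join these pairs into dashed edges. If the result has the prescribed loop order and labels, send the graph to $\lambda_s$ times the result. Send all other graphs to zero. This commutes with $\delta$. It commutes with cutting if $\lambda_s=2(r-s)\lambda_{s+1}$ for $s<\ell$, and these equations can be solved with $\lambda_0=1$. Composing with the map that kills dashed graphs gives the projection, which is therefore zero on cohomology.
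\end{proof}

\subsection{A poset of handlebodies}\label{ss:poset}
Fix $\Sigma$ and a degree bound $J\geq1$. Put $W=J+3$ and $N=W+3$. From now on we use only connected graphs of weight at most $W$. They have at most $W$ vertices and fewer than $N$ hairs. By \eqref{eq:degree} this does not change the homology in degrees $\leq J$.

Let $\overline M$ be the connected sum of $g=(J+2)WN$ copies of $S^p\times S^{q+1}$, and let $M=\overline M\setminus\{\infty\}$. Choose points $s\neq s'$ in $S^p$, an arc $I\subset S^{q+1}$, and points $t_1,\dots,t_N$ in order on $I$. In the $k$-th summand put
\[ P_k=\{s\}\times S^{q+1},\qquad Q_{k,i}=S^p\times\{t_i\}. \]
Choose an arc $A_k$ that starts at $\infty$ and ends by running along $\{s'\}\times I$. These arcs should be disjoint away from $\infty$, miss all the $P_k$, and otherwise miss the strips $S^p\times I$. Let $\mathcal Z$ consist of the sets
\[ \{\infty\},\qquad Z_{k,i}=A_k\cup Q_{k,i},\qquad Z_{k,*}=A_k\cup(S^p\times I). \]
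Triangulate $\overline M$ so that all unions of these sets are full subcomplexes. For such a union $Z$, let $f_Z$ be the simplicial function that is $0$ on $Z$ and $1$ on the other vertices. Fix small numbers $0<\ve_0<\dots<\ve_W$.

A \emph{state} is a tuple $u=(u_1,\dots,u_g)$ in which each $u_k$ is either $*$ or a non-empty subset of $\{1,\dots,N\}$. Its \emph{size} is the number of entries different from $*$. Let $Z(u)$ be the union of the $Z_{k,*}$ with $u_k=*$ and the $Z_{k,i}$ with $i\in u_k$. Put
\[ U(u)=\{f_{Z(u)}>\ve_W\}, \]
and write $u\leq u'$ if $Z(u)\supset Z(u')$. Then $U(u)\subset U(u')$. The least state is $v=(*,\dots,*)$.

The manifold $U(v)$ is the interior of $\natural_g\,S^p\times D^{q+1}$. Frame it by the standard embedding in $\R^m$. This framing extends to $M$, because $TM$ is trivial and $M$ retracts up to homotopy onto $U(v)$.

Changing an entry from $*$ to a singleton gives an isotopy equivalence. Each further element of $u_k$ deletes a boundary-parallel $p$-disk. This adds a trivial $q$-handle, whose core sphere is a meridian of the deleted disk. Thus, up to homotopy of framings, $U(u)$ is the interior of a \emph{standard handlebody}: the complement in the Euclidean disk $D^m$ of a trivial string link with components of dimensions $p$ and $q$.

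Next we choose labels. Let $a_k$ be a Thom form of $P_k$, pulled back from $S^p$ and supported in a thin tube. Let $b_{k,i}$ be a Thom form of $Q_{k,i}$ supported in $\{f_{Z_{k,i}}<\ve_0\}$. For $i<N$, let $c_{k,i}$ be a $q$-form supported in $\{f_{Z_{k,*}}<\ve_0\}$ with
\[ dc_{k,i}=b_{k,i}-b_{k,i+1}. \]
Let $\A\subset\Omega^*(M)$ be the span of these forms, and put
\[ \Delta=\sum_k\bigl(a_k\otimes b_{k,1}+(-1)^m\iota(a_k\otimes b_{k,1})\bigr). \]
We choose the orientations so that $\Delta$ is cohomologous to the differential of a form with the singularity of the framing. This is possible because that differential represents the diagonal class up to sign.

Let $\A(u)$ be the quotient of $\A$ by the $b_{k,i}$ with $i\in u_k$, and by all $b_{k,i}$ and $c_{k,i}$ with $u_k=*$. Restriction identifies $H^*(\A(u))$ with $\tilde H^*(U(u))$. Write $G(u)=G(\A(u),\Delta)$ and $H_*(u)=H_*(\A(u),\Delta)$. Both $G_*(u)$ and $H_*(u)$ are covariant in $u$.

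Let $\sigma$ be a choice of $i_k\in u_k$ for each $u_k\neq*$. In $\A(u)$ we then have $b_{k,1}=d(c_{k,1}+\dots+c_{k,i_k-1})$. This gives a symmetric element $\beta_\sigma$ with $d\beta_\sigma=\Delta$. By (G1) and (G2),
\begin{equation}\label{eq:untwist}
 H_*(u)\cong H_*\bigl(\tilde H^*(U(u)),0\bigr).
\end{equation}
The right side is graded by loop order and by the labels. By (G2), changing $\sigma$ changes \eqref{eq:untwist} only by terms that lower the number of hairs and raise the loop order. In particular, the part $H^+_*(u)$ of positive loop order is well defined.

The following proposition is proved in Appendix~\ref{s:norm}. We write $(x,y)$ for the points of $M\times M$. The \emph{$y$-degree} of a form is the least degree in $y$ among its non-zero components.

\begin{Prop}\label{prop:norm}
There is a form $\omega$ on $C_2(M)$ with the following properties.
\begin{enumerate}
\item It has the singularity of the framing, and $d\omega=\Delta$.
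\item Its $y$-degree is at least $p$ wherever $f_Z(y)\leq\ve_t$ and $f_Z(x)\geq\ve_{t+1}$ for some $Z\in\mathcal Z$ and $t<W$.
\item There are compact handlebodies $V_0\subset\dots\subset V_W\subset V\subset U(v)$, each inside the interior of the next and each isotopy equivalent to $U(v)$. There is a framed embedding of $V$ in a ball of $\Sigma^\bullet$, and a propagator $\omega_\Sigma$ of $\Sigma$ that equals $\omega$ on $C_2(V)$. Both $\omega$ and $\omega_\Sigma$ have $y$-degree at least $q$ wherever $x\in V_t$ and $y\notin\inn V_{t+1}$.
\end{enumerate}
\end{Prop}

\subsection{Integrals for handlebody bundles}
Let $U$ be one of the $U(u)$, or $\inn V_0$.

\begin{Def}
A \emph{datum} over a smooth simplex $B$ is a triple $(\tau,\phi,\tilde\omega)$ that satisfies the following conditions for some compact set $K\subset U$.
\begin{enumerate}
\item $\tau$ is a vertical framing of $B\times M$, equal to the fixed framing outside $K$.
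\item $\phi=\mathrm{id}+\psi:\Omega^*(M)\to\Omega^*(B\times M)$ is a continuous chain map. The form $\psi(\alpha)$ is supported in $B\times K$ and depends only on $\alpha|_K$.
\item $\tilde\omega$ is a form on $B\times C_2(M)$ with the singularity $\tau$. It satisfies $d\tilde\omega=(\phi\otimes\phi)\Delta$, and $\tilde\omega=(\phi\otimes1)\omega$ wherever $y\notin K$.
\end{enumerate}
\end{Def}

The last formula makes sense because $\omega(\cdot,y)$ is smooth near $K$. The data form a simplicial set. The smooth singular complex of $\Diff_c(U)$ acts on it by pullback. Let $X(U)$ be the component of the homotopy orbit space that contains the fixed framing with $\phi=\mathrm{id}$ and $\tilde\omega=\omega$. We put $X(u)=X(U(u))$. A datum for $u$ is also a datum for every $u'\geq u$. Thus $u\mapsto X(u)$ is a strictly commutative diagram of pointed simplicial sets.

The \emph{variation} of $f\in\Diff_c(U)$ is the map $H^q(U)\to H^q_c(U)$ given by $\alpha\mapsto f^*\alpha-\alpha$. Its target is zero if $m$ is odd.

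\begin{Lem}\label{lem:cover}
Up to homotopy, $X(U)$ is the covering space of $\BD(U)$ that corresponds to the kernel of the variation. In particular, it is an H-space.
\end{Lem}
\begin{proof}
The cohomology $H^*(U)$ lies in degrees $\leq q$, and $H^*_c(U)$ lies in degrees $\geq p+1\geq q$. The de Rham complexes are homotopy equivalent to their cohomology by continuous operators. So the simplicial vector space of operators $\psi$ has homotopy groups
\[ \pi_i=\bigoplus_s\Hom(H^s(U),H_c^{s-i}(U)). \]
These vanish for $i>0$. The group $\pi_0$ is $\Hom(H^q(U),H^q_c(U))$, and diffeomorphisms act on the class of $\phi=\mathrm{id}$ through their variation.

Fix $(\tau,\phi)$ over $B$. A partition of unity gives a form that satisfies (3) except for the equation on its differential. The error in this equation is a closed basic $m$-form with compact support in $B\times C_2(U)$. Its class in $H_c^m(U\times U)$ can be computed over any vertex of $B$. Hence $\tilde\omega$ exists over a union of components of the space of pairs $(\tau,\phi)$.

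There the choices of $\tilde\omega$ form a torsor under the symmetric, closed, basic $(m-1)$-forms with compact support. These form a contractible simplicial vector space, since $H_c^i(U\times U)=0$ for $i\leq2p+1$ and $m-1\leq 2p+1$. This proves the first claim. A standard handlebody is a product with an interval, so stacking makes $\BD(U)$ an H-space.
\end{proof}

Choose a compactly supported function $\rho$ on $M$ that equals $1$ on a neighborhood of $\{f_{\{\infty\}}\geq\ve_0\}$. For a graph $\Gamma$ with labels in $\A$, let $I(\Gamma)\in\Omega^*(B)$ be the integral of \S\ref{ss:integrals}. We use $\tilde\omega$ on the edges, $\phi(\alpha)$ on a hair labelled $\alpha$, and a factor $\rho$ at each vertex.

\begin{Lem}\label{lem:I}
The integrals give maps of differential graded algebras
\[ I:\Lambda G(u)\to\Omega^*(X(u)), \]
natural in $u$. The generators vanish at the base point.
\end{Lem}
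\begin{proof}
Let $Z\in\mathcal Z$ be contained in $Z(u)$. Consider a configuration of the vertices of a connected graph in which some vertex has $f_Z\leq\ve_0$. One of the $W$ shells $\ve_t<f_Z<\ve_{t+1}$ contains no vertex. Let $O$ be the set of vertices with $f_Z\leq\ve_t$; they lie outside $U(u)$.

We count the degree of the integrand in the variables of $O$. A hair at $O$ contributes at least $p$. An edge with both ends in $O$ carries the fixed form and contributes $m-1\geq2p$. An edge with exactly one end $y$ in $O$ carries $\omega+(\psi\otimes1)\omega$. It contributes at least $p$, because Proposition~\ref{prop:norm}(2) applies both at the given pair of points and on $K\times\{y\}$. So the degree is at least
\[ p\sum_{o\in O}\val(o)\ \geq\ 3p|O|\ \geq\ m|O|. \]
The degree exceeds $m|O|$, and the integrand vanishes, in each of the following cases:
\begin{enumerate}
\item[(a)] a vertex of $O$ has a hair $b_{k,i}$ or $c_{k,i}$ (note that $q>p$ if $m=6$);
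\item[(b)] a vertex of $O$ has valence at least four;
\item[(c)] the integrand is multiplied by $d\rho$ at a vertex of $O$.
\end{enumerate}

By (a), $I$ vanishes on every graph with a label that is killed in $\A(u)$. Now take $Z=\{\infty\}$. By (c), the terms with $d\rho$ drop out of Stokes' formula. By (b), the factor $\rho^2$ on a two-point face may be replaced by $\rho$. The remaining terms give $dI=ID$.

The integrals are invariant under $\Diff_c(U(u))$, so they define forms on $X(u)$. Naturality holds by construction. A generator of degree zero has the value $\int\rho\, a_ka_{k'}a_{k''}=0$ at the base point.
\end{proof}

Write $\pi_j(u)=\pi_jX(u)\otimes\R$. The maps $I$ induce natural maps
\[ \kappa:\pi_j(u)\to H_j(u). \]
By Lemma~\ref{lem:linear} in Appendix~\ref{s:linear}, $\kappa$ is induced by a natural chain map $\mathcal P(u)\to G_*(u)$, where $H_j\mathcal P(u)=\pi_j(u)$ for $j\geq1$ and $H_0\mathcal P(u)=0$. Let $\E(u)$ be the mapping cone of this chain map.

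Replacing every entry $u_k\neq*$ by one of its elements gives a state $u''\geq u$ for which $v\to u''$ induces equivalences on $\mathcal P$ and on $G_*$. So the homology groups of $\mathcal P(v)$, $G_*(v)$ and $\E(v)$ are compatible direct summands of those for $u$. We put
\[ \bar\pi_j(u)=\pi_j(u)/\pi_j(v),\qquad \bar H_j(u)=H_j(u)/H_j(v). \]

\subsection{Borromean families and string links}
We obtain the families we need by graphing; compare \cite{Koy}. The second one below is a form of Watanabe's parametrized Borromean rings \cite{W1,W2}.

Let $Y_0\subset\R^{q+1}$ be a standard boundary connected sum of thickened spheres, and let $D\subset Y_0$ be a small interior ball. Put
\[ Y'=Y_0\times D^p,\qquad Y=(Y_0\setminus\inn D)\times D^p. \]
Then $Y$ is a standard handlebody. Its core spheres are $S_1=\partial D$, of dimension $q$, and the spheres $S_2,\dots$ of $Y_0$. Given a based map $D^p\to Y_0$, delete from $Y'$ a neighborhood of its graph. This neighborhood is identified with $D\times D^p$ by translations. The derivative of the identification is a shear, and so is canonically homotopic to the identity. We obtain a map
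\[ \Omega^pY_0\to\BD(Y). \]

Consider a $Y$-bundle over $S^j$ with zero variation. Closed forms on $Y$ extend to closed forms on the total space that are standard near the boundary and on the base fiber. Integrating the product of three extensions defines the \emph{triple form} on $\tilde H^*(Y)$. This is what $\kappa$ assigns to a single trivalent vertex.

\begin{Lem}\label{lem:push}
\begin{enumerate}
\item Let $m$ be even and $Y_0\simeq S^q$. The generator of $\pi_qY_0$ gives an element of $\pi_1\BD(Y)$ whose variation, as a bilinear form on $H^q(Y)$, is $\pm(S_1\otimes S_2-(-1)^qS_2\otimes S_1)$.
\item Let $Y_0\simeq S^{p_2}\vee S^{p_3}$ with $p_2,p_3\in\{p,q\}$, and let $j=p_2+p_3-p-1\geq1$. The Whitehead product gives an element of $\pi_j\BD(Y)$ with zero variation and with triple form $\pm S_1S_2S_3$. Its image in $\pi_j\BD(Y')$ is zero for every framing of $Y'$ that extends the framing of $Y$.
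\end{enumerate}
\end{Lem}
\begin{proof}
Both bundles become trivial when any one handle is filled. For $S_1$ this holds by construction, and for the other handles it holds because the class in $\pi_*Y_0$ dies. So each non-zero term of the variation or of the triple form involves every handle. In particular, the variation in (2) is zero.

Let $\Xi\cong D^p\times S^j$ be the track of the graph in $Y'\times S^j$, with $j=1$ in case (1). Let $\eta_i$ be closed forms dual to the $S_i$. For $i\geq2$ take them on $Y'$, with disjoint supports that miss $D\times D^p$.

(1) The monodromy $f$ is isotopic to the identity in $Y'$. Hence $f^*\eta_2-\eta_2=d\nu$, where $\nu$ has compact support in $Y'$ and $\int_{D^p}\nu=\pm\int_\Xi\eta_2=\pm1$. Stokes' theorem gives $\int_Yd\nu\wedge\eta_1=\pm1$. The symmetry of the variation follows from $\int(f^*(\alpha\wedge\beta)-\alpha\wedge\beta)=0$, since the intersection form of $Y$ vanishes.

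(2) The map $\Xi\to Y_0$ factors through $S^{p_2+p_3-1}$. So for $i=2,3$ we have $\eta_i=d\nu_i$ near $\Xi$, where $\nu_i$ vanishes near $\partial\Xi$ and over the base point. Cut off the $\nu_i$ and use the extensions $\tilde\eta_i=\eta_i-d\nu_i$. Then $\tilde\eta_2\wedge\tilde\eta_3=d\nu$, where $\nu=\pm\eta_2\wedge\nu_3$ near $\Xi$. By Stokes' theorem the triple product is $\pm\int_\Xi\eta_2\wedge\nu_3$. This is Whitehead's integral for the mixed Hopf invariant of the Whitehead product, so it equals $\pm1$.

For the Euclidean framing of $Y'$, the filled family is trivial. Any other extension differs from it, up to homotopy, by a map $(D,\partial D)\to SO(m)$. In the filled family this map is carried along with the moving ball. The resulting framings are classified by the $p$-fold looping of a map $Y_0\to\mathrm{Map}_\partial(Y_0,SO(m))$. The target is a topological group, so this map kills Whitehead products.
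\end{proof}

We use the following case of \cite[Corollary~1.3]{FTW}. Consider string links of disks $D^{m_i}$ in $D^m$ with $m-m_i\geq3$. Let $\overline{\mathrm{Emb}}$ be the homotopy fiber of the map from embeddings to immersions, based at the trivial link. For $j\geq1$, the space $\pi_j\overline{\mathrm{Emb}}\otimes\R$ is the direct sum of the degree $j$ parts of two graded spaces:
\begin{itemize}
\item the homology of the graphs of \S\ref{ss:graphs} with at least one hair, where there is one label of degree $m-1-m_i$ for each component, and $d_\A=\Delta=0$;
\item the span of the vertex-free graphs. Such a graph is a segment with ends colored by components $i,i'$. It has degree $m-1-m_i-m_{i'}$ and reversal sign $(-1)^{m+m_im_{i'}}$.
\end{itemize}

\begin{Lem}\label{lem:dim}
For $1\leq j\leq J$ we have $\dim\bar\pi_j(u)\leq\dim\bar H_j(u)<\infty$.
\end{Lem}
\begin{proof}
Filling all handles gives a map $\BD(U(u))\to\BD(D^m)$ with a section. Its homotopy fiber consists of thickened string links together with a homotopy from their derivative to the constant map. By the Smale--Hirsch theorem, this is a union of components of $\overline{\mathrm{Emb}}$. The codimensions are at least $m-q=p+1\geq3$. Apply the cited result to $u$ and to $v$. By \eqref{eq:untwist} and Lemma~\ref{lem:cover}, it remains to account for the segments.

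A segment has positive degree only if $m$ is even and $m_i=m_{i'}=p$, and then its degree is $1$. Such components correspond to $q$-handles. There is one segment for each pair of distinct $q$-handles, and one more for each $q$-handle if $q$ is odd. Embed the handlebody of Lemma~\ref{lem:push}(1) along the two given handles, or along two parallel copies of the one given handle. The resulting variations are linearly independent. So passing to the covering $X(u)$ lowers the dimension by at least the number of segments.
\end{proof}

\subsection{Realization of trees}

\begin{Lem}\label{lem:tree}
If $u$ has at least $W+3$ entries equal to $*$, then for $j\leq J$
\[ H_j(u)=\im\kappa+H_j^+(u)+H_j(v). \]
\end{Lem}
\begin{proof}
By Lemma~\ref{lem:excess}, the quotient $H_*(u)/H^+_*(u)$ is spanned by trivalent trees labelled by core spheres of $U(u)$. Write $t(\lambda)$ for the image of $\kappa(\lambda)$ in this quotient. The trees without a meridian label come from $H_*(v)$. Let $T$ be a tree with a meridian label. We construct a homotopy class $\lambda$ with
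\[ t(\lambda)=\pm T+(\mbox{terms of higher weight}). \]
The lemma then follows by descending induction on the weight.

If $T$ has one vertex, embed the handlebody $Y$ of Lemma~\ref{lem:push}(2) along parallel copies of the three labels, with $S_1$ along a meridian. This gives $\lambda$.

Otherwise we use induction on the number of vertices. The tree $T$ has at least two vertices that carry two hairs. Choose one of them that does not carry a fixed meridian hair. Choose also an index $k$ with $u_k=*$ whose sphere is not a label of $T$. Let $u^1$, $u^2$ and $u'$ be obtained by changing $u_k$ to $\{1\}$, $\{2\}$ and $\{1,2\}$. There are two maps
\[ f_i:X(u')\to X(u^i)\simeq X(u)\qquad(i=1,2). \]
Cut the edge at the chosen vertex. This gives a one-vertex tree $T_1$ and a smaller tree $T_2$. Label the new hair of $T_1$ by the new meridian of $U(u')$. Label the new hair of $T_2$ by the $k$-th sphere of $U(v)$.

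By induction, $T_2$ is realized by some $\lambda_2\in\pi_{j_2}X(u)$. Realize $T_1$ by a Borromean family $\lambda_1\in\pi_{j_1}X(u')$ as above. The new meridian is a sphere in $S^{q+1}$ that separates $t_1$ from $t_2$. It bounds a disk in each of $U(u^1)$ and $U(u^2)$, and these disks miss the other two handles of $Y$. So in both manifolds the embedding of $Y$ extends, up to isotopy, to $Y'$. By Lemma~\ref{lem:push}(2), $f_1\lambda_1=f_2\lambda_1=0$.

Since $X(u')$ is an H-space, there is a map $F:S^{j_1}\times S^{j_2}\to X(u')$ that restricts to $\lambda_1$ and $\lambda_2$ on the axes. The maps $f_1F$ and $f_2F$ are homotopic on $S^{j_1}\vee S^{j_2}$. Let $\lambda\in\pi_{j_1+j_2}X(u)$ be their difference class.

Let $z$ be a cocycle of trivalent trees with closed labels in $\A(u)$. By (G2) it gives a closed form on $X(u)$, computed with the propagator $\tilde\omega-(\phi\otimes\phi)\beta_\sigma$. Its pullbacks under $f_1$ and $f_2$ are computed in the same way on $X(u')$, with the choices $i_k=1$ and $i_k=2$. The two elements $\beta_\sigma$ differ by the symmetrization $\beta$ of $\pm a_k\otimes c_{k,1}$. So the difference of the two pullbacks is the integral of
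\[ \exp(\pm\cut_\beta)z-z. \]
The term with $r$ cuts is a cocycle of trivalent forests with $r+1$ components. Trivalent trees have the least degree for their labels, so this term is a sum of products of $r+1$ tree cocycles. Classes of degree zero vanish on $X(u')$, and products of three classes of positive degree vanish on $S^{j_1}\times S^{j_2}$. Therefore
\[ \langle z,t(\lambda)\rangle=\pm\langle\cut_\beta z,\ t(\lambda_1)\otimes t(\lambda_2)\rangle. \]
Thus $t(\lambda)$ is obtained by joining a hair of $t(\lambda_1)$ labelled by the new meridian to a hair of $t(\lambda_2)$ labelled by the $k$-th sphere. Its term of lowest weight is $\pm T$.
\end{proof}

\subsection{Realization of graphs with loops}

\begin{Prop}\label{prop:induction}
Let $1\leq j\leq J$, and let $u$ have size at most $r_j=(J-j)WN$. Then
\begin{enumerate}
\item $H_j^+(u)\subset\im\kappa$;
\item $\kappa$ induces an isomorphism $\bar\pi_j(u)\to\bar H_j(u)$.
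\end{enumerate}
\end{Prop}
\begin{proof}
We use induction on $j$. Statement (2) is trivially true in degree $0$, since a graph with a meridian label has positive degree. All states below have size at most $r_{j-1}$, so they have at least $2WN$ entries equal to $*$.

For such a state $u$, the induction hypothesis and the splitting give
\begin{equation}\label{eq:const}
 H_i\E(v)\cong H_i\E(u)\qquad(i<j).
\end{equation}
There is an exact sequence
\[ 0\to H_j(u)/\im\kappa\to H_j\E(u)\to\ker\bigl(\kappa|\pi_{j-1}(u)\bigr)\to0. \]
By (2) in degree $j-1$, the last term is the same for $u$ and for $v$. Let $L(u)$ be the image of $H_j^+(u)$ in $H_j\E(u)$. Lemma~\ref{lem:tree} gives
\begin{equation}\label{eq:span}
 H_j\E(u)=L(u)+H_j\E(v).
\end{equation}
Statement (1) says that $L(u)=0$.

Let $u$ have size at most $r_{j-1}-W$. Let $\gamma\in H_j^+(u)$ be homogeneous in loop order and labels under \eqref{eq:untwist}. Choose $W$ indices $k$ with $u_k=*$ whose spheres are not labels of $\gamma$. Let $\Pi$ be the poset of states obtained by replacing these $W$ entries by arbitrary non-empty subsets. It has a least element, so it is contractible. We have $u\leq u'$ for all $u'\in\Pi$.

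\smallskip\noindent
\emph{Step 1: $\gamma$ vanishes in $\mathrm{hocolim}_\Pi\,G_*$.}
Let $\A'$ be the quotient of $\A$ that is defined like $\A(u)$, except that nothing is killed for the chosen indices. Each $G_*(u')$ is the subcomplex of $G_*(\A',\Delta)$ spanned by the graphs that avoid the labels $b_{k,i}$ with $i\in u'_k$. A graph has fewer than $N$ hairs. So the states $u'\in\Pi$ whose complex contains a given graph form a non-empty poset with a least element. Therefore
\[ \mathrm{hocolim}_\Pi\, G_*\simeq G_*(\A',\Delta). \]
For each chosen index, the inclusion of the span of $a_k,b_{k,1}$ into the labels of that index is a quasi-isomorphism. Use (G1) for these indices, and (G1) and (G2) for the others. We are then in the situation of Lemma~\ref{lem:die} with $r=W$, and so $\gamma$ vanishes.

\smallskip\noindent
\emph{Step 2: $\gamma$ vanishes in $\mathrm{colim}_\Pi\,H_j\E$.}
Consider the spectral sequence
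\[ H_s(\Pi;H_i\E)\Rightarrow H_{s+i}(\mathrm{hocolim}_\Pi\,\E). \]
By \eqref{eq:const}, the coefficient systems with $i<j$ are constant, so their higher homology vanishes. Hence $\mathrm{colim}_\Pi H_j\E$ injects into $H_j(\mathrm{hocolim}_\Pi\,\E)$. The image of $\gamma$ in the latter group is zero by Step~1.

\smallskip\noindent
\emph{Step 3: $\gamma$ comes from graphs with more hairs.}
For $u'\in\Pi$, let $\sigma$ choose one element from each of the $W$ new entries. Replacing those entries by the chosen singletons gives a state that is $\geq u'$ and equivalent to $u$. We obtain retractions
\[ f_\sigma:H_j\E(u')\to H_j\E(u),\qquad f_\sigma:H_j(u')\to H_j(u). \]
Let $L'\subset H_j\E(u)$ be the sum of the images of all the differences $f_\sigma-f_{\sigma'}$. Modulo $L'$ the retractions do not depend on $\sigma$. They therefore define a map
\[ \mathrm{colim}_\Pi\,H_j\E\to H_j\E(u)/L' \]
that extends the projection from $H_j\E(u)$. By Step~2, the image of $\gamma$ lies in $L'$. The differences vanish on $H_j\E(v)$. Using \eqref{eq:span} for $u'$ and letting $\gamma$ vary, we obtain
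\begin{equation}\label{eq:descent}
 L(u)\subset\sum(f_\sigma-f_{\sigma'})L(u').
\end{equation}
Here the sum is over states $u'$ whose size exceeds that of $u$ by $W$.

All the $f_\sigma$ induce the same map on the homology of the handlebodies, since each of them kills the new meridians. Under \eqref{eq:untwist}, $f_\sigma$ is this map on labels plus terms that lower the number of hairs and raise the loop order, by (G2). So $f_\sigma-f_{\sigma'}$ maps $H^+_j(u')$ to $H^+_j(u)$ and strictly lowers the number of hairs. Any composite of $N$ such differences is therefore zero.

If $u$ has size at most $r_j=r_{j-1}-NW$, we can apply \eqref{eq:descent} $N$ times. This gives $L(u)=0$, which is (1). By (1) and Lemma~\ref{lem:tree}, the map $\bar\pi_j(u)\to\bar H_j(u)$ is surjective. By Lemma~\ref{lem:dim} it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma\in H_j(\GC_m)$ and take $J=j$. In $\A(v)$ we have $\Delta=0$, so the graphs without hairs form a direct summand of $G(v)$. Thus $\gamma\in H_j^+(v)$. By Proposition~\ref{prop:induction}, $\gamma=\kappa(\lambda)$ for some $\lambda\in\pi_j(v)$. By Lemma~\ref{lem:cover}, $\lambda$ is represented by a real linear combination of families of data supported in $\inn V_0$.

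Insert such a family into $\Sigma^\bullet$ by the embedding of Proposition~\ref{prop:norm}(3). The result is a framed bundle supported in a ball. Define a form on its $C_2$-bundle by $\tilde\omega$ on $C_2(V)$, by $(\phi\otimes1)\omega_\Sigma$ where $y\notin K$, and symmetrically where $x\notin K$. These definitions agree on their overlaps. The form is closed because the $b_{k,1}$ vanish on $V$. It has the correct values at infinity because $\psi(1)$ is closed and compactly supported, so that $\phi(1)=1$. Hence it is a propagator.

Consider a graph without hairs, in either $M$ or $\Sigma$, and a configuration with a vertex outside $V_W$. Some shell $\inn V_{t+1}\setminus V_t$ is empty. Let $O$ be the set of vertices outside $V_t$. As in Lemma~\ref{lem:I}, the integrand has degree at least
\[ \tfrac{m-1}{2}\cdot3|O|>m|O| \]
in the variables of $O$; here we use $q\geq(m-1)/2$. So the integrand vanishes. On the configurations inside $V_W$ the two integrands coincide. Kontsevich's classes of the inserted bundles are therefore given by the hairless component of $\kappa(\lambda)$, which is $\gamma$.
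\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further directions}\label{s:further}

For $m=3$ and $\Sigma=S^3$ the analogue of Theorem~\ref{thm:main} fails, by Hatcher's proof of the Smale conjecture \cite{Hat}. So for disks only one dimension $m\geq3$ is left undecided.

\begin{Prob}
Does Theorem~\ref{thm:main} hold for $m=4$?
\end{Prob}

The trivalent case is Watanabe's theorem \cite{W3}. Our proof fails for $m=4$ in two places. The degree count in Lemma~\ref{lem:I} needs $3p\geq m$. Also, the handlebodies acquire $1$-handles, so Lemma~\ref{lem:dim} would involve string links of codimension two.

Proposition~\ref{prop:induction}(2) shows that, in its range, the kernel of $\kappa$ does not change when meridian handles are added. It does not identify this kernel.

\begin{Prob}
Is the kernel of the map in Theorem~\ref{thm:main} for $D^m$ accounted for by Pontryagin classes and algebraic $K$-theory, as the computations in \cite{KRW,KrRW} suggest?
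\end{Prob}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Normalization of the propagator}\label{s:norm}

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
Choose $V\subset U(v)$ isotopy equivalent to $U(v)$. Embed it in a Euclidean ball in the collar of $\Sigma^\bullet$ by a scaled copy of the standard embedding.

\smallskip\noindent
\emph{Step 1: a first choice.}
By the choice of $\Delta$ there is a form $\omega_0$ that satisfies (1). Let $V'$ be a slight enlargement of $V$. On $C_2(V')$, the difference between $\omega_0$ and the Gauss form is closed and basic. The group $H^{m-1}(V'\times V')$ is spanned by those $a_k\otimes a_{k'}$ that have degree $m-1$. Subtract a symmetric combination of these forms, and then the differential of a cut-off primitive. We may thus assume that $\omega_0$ is the Gauss form on $C_2(V)$. Since $V$ lies in a ball, we can likewise choose a propagator $\omega_\Sigma$ that is the Gauss form on $C_2(V)$.

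\smallskip\noindent
\emph{Step 2: property (2).}
Let $R\subset M\times M$ be the closed set described in (2). It misses the diagonal. Consider a non-empty slice $R_y=\{x:(x,y)\in R\}$. It is a compact polyhedron, and its complement in $\overline M$ is an intersection of sets $\{f_Z<\ve_{t(Z)+1}\}$ with $Z\in\mathcal Z$. Since the $\ve_t$ are small, this complement retracts linearly onto the intersection $Z_y$ of the corresponding sets $Z$.

The set $Z_y$ is $\{\infty\}$, an arc $A_k$, or one of the $Z_{k,i}$ or $Z_{k,*}$. So it is contractible or homotopy equivalent to $S^p$. By duality, $H^i(R_y)\cong H_{m-i}(\overline M,Z_y)$. This has two consequences.
\begin{itemize}
\item $H^i(R_y)=0$ for $i>q+1$.
\item A class in $H^{q+1}(R_y)$ is determined by its periods over those $P_k$ for which $Z_y$ contains no $Q_{k,i}$. For these $k$, the point $y$ lies outside a fixed tube $T_k$ around $P_k$ that contains the support of $a_k$.
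\end{itemize}

We now raise the $y$-degree near $R$ one step at a time, without keeping the form symmetric. Suppose that the current form $\omega'$ has $y$-degree at least $s$ near $R$, where $s\leq p-1$. Let $\alpha$ be its component of bidegree $(m-1-s,s)$. Since $\Delta$ has $y$-degree at least $p$, we have $d_x\alpha=0$ near $R$.

Suppose that $\alpha(\cdot,y)$ is exact near $R_{y_0}$ for all $y$ close to any given $y_0$. Then we can solve $d_x\mu=\alpha$ near $R$. Indeed, $R_y\subset R_{y_0}$ for $y$ close to $y_0$, so we can solve locally in $y$, and a partition of unity in $y$ commutes with $d_x$. Cut off $\mu$ in a small neighborhood of $R$. Then $\omega'-d\mu$ has $y$-degree at least $s+1$ near $R$.

For $s\leq p-2$, the form $\alpha$ has degree greater than $q+1$ in $x$, so the exactness is automatic. For $s=p-1$, we first remove the periods. The $(p-1)$-form
\[ \xi_k(y)=\int_{x\in P_k}\omega'(x,y) \]
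on $M\setminus P_k$ satisfies $d\xi_k=\pm a_k$. We have $H^{p-1}(M\setminus P_k)=0$, because $H^{p-1}(M)=0$ and $[a_k]\neq0$. So there is a form $\nu_k$ on $M$ with $d\nu_k=\xi_k$ outside $T_k$. Subtract the forms $\pm d(b_{k,1}\otimes\nu_k)$. They have pure bidegree $(q+1,p-1)$, and they make the relevant periods vanish. The previous paragraph now applies.

Altogether we have found a smooth form $\mu$ on $M\times M$ such that $\omega_0-d\mu$ satisfies (2). All components of $\mu$ have degree less than $p$ in $y$. So all components of $d\mu$ have degree at least $q\geq p$ in $x$. Therefore the symmetric form
\[ \omega=\omega_0-d\mu-(-1)^m\iota^*d\mu \]
satisfies both (1) and (2). The corrections vanish on $V\times V$.

\smallskip\noindent
\emph{Step 3: property (3).}
Choose nested neighborhoods $V_t\subset V$ of a $p$-dimensional spine, for real $0\leq t\leq W$. Choose a smooth homotopy, preserving each $V_t$, from the identity to a map $r$ into the spine. Let $h$ be its homotopy operator, acting in the variable $x$, so that $dh+hd=1-r^*$.

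Let $\chi_t$ equal $1$ on $V_t$ and be supported in $V_{t+1/3}$. Let $\chi'_t$ equal $1$ outside $\inn V_{t+1}$ and vanish on $V_{t+2/3}$. For $t=W-1,\dots,0$ in turn, put
\[ \mu_t=\chi_t(x)\chi_t'(y)\,h\omega \]
and replace $\omega$ by $\omega-d\mu_t-(-1)^m\iota^*d\mu_t$.

Where $x\in V_t$ and $y\notin\inn V_{t+1}$, the new form is $r^*\omega+h\Delta$. Its components have degree at most $p$ in $x$, so its $y$-degree is at least $q$. The operator $h$ preserves the degree in $y$. Hence $d\mu_t$ preserves (2) and the conditions already obtained for larger $t$. The term $\iota^*d\mu_t$ vanishes on all the regions concerned.

Apply the same operations to $\omega_\Sigma$. They do not change its values at infinity, where $h\omega_\Sigma=0$. On $C_2(V)$ the operations use only values on $C_2(V)$. So the two resulting forms still agree there.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A chain complex for the homotopy groups}\label{s:linear}

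The following standard construction needs no finiteness assumption on $X(u)$.

\begin{Lem}\label{lem:linear}
There is a diagram of chain complexes $\mathcal P(u)$ with $H_j\mathcal P(u)=\pi_j(u)$ for $j\geq1$ and no other homology, and a natural chain map $\mathcal P(u)\to G_*(u)$ that induces $\kappa$.
\end{Lem}
\begin{proof}
The differential of $\Lambda G(u)$ is at most quadratic and preserves the positive weight. So $\mathfrak g=G_*(u)[-1]$ is a finite-dimensional nilpotent differential graded Lie algebra, functorial in $u$. Let $\Omega_\bullet$ denote the smooth forms on simplices. The integrals are a natural pointed map from $X(u)$ to the Maurer--Cartan space $\mathrm{MC}(\Omega_\bullet\otimes\mathfrak g)$. The homotopy groups of this space are $H_j(u)$ \cite{Be}, and the induced map is $\kappa$.

The base component of the Maurer--Cartan space is the orbit of $0$ under the contractible gauge group $\exp(\Omega_\bullet\otimes\mathfrak g)^0$ \cite{Hi}. The stabilizer is
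\[ \mathsf G=\exp Z^0(\Omega_\bullet\otimes\mathfrak g). \]
So this component is naturally equivalent to $\overline W\mathsf G$. After a natural replacement of $X(u)$ by an equivalent reduced simplicial set, we obtain a natural homomorphism from its Kan loop group to $\mathsf G$. Since $\mathsf G$ is nilpotent and uniquely divisible, this homomorphism extends to the dimensionwise Malcev completion.

The space $X(u)$ is nilpotent by Lemma~\ref{lem:cover}. Hence the completion has the homotopy groups $\pi_{*+1}X(u)\otimes\Q$ \cite[Chapters IV and V]{BK}. Taking logarithms gives a natural map of simplicial rational vector spaces to $Z^0(\Omega_\bullet\otimes\mathfrak g)$. Let $\mathcal P(u)$ be the normalized chain complex of the source, tensored with $\R$ and shifted up by one. Integration over simplices gives the required map to $G_*(u)$.
\end{proof}

\begin{thebibliography}{KrRW}
\bibitem[Be]{Be} A. Berglund, \emph{Rational homotopy theory of mapping spaces via Lie theory for $L_\infty$-algebras}, Homology Homotopy Appl. 17 (2015).
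\bibitem[Bj]{Bj} A. Bj\"orner, \emph{The homology and shellability of matroids and geometric lattices}, in: Matroid Applications, Cambridge Univ. Press, 1992.
\bibitem[Bo]{Bo} M. Borinsky, \emph{On the Euler characteristic of the commutative graph complex and the top weight cohomology of $\mathcal M_g$}, with an appendix by D. Zagier, arXiv:2405.04190.
\bibitem[BW]{BW} B. Botvinnik, T. Watanabe, \emph{Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.
\bibitem[BK]{BK} A. K. Bousfield, D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
\bibitem[Br]{Br} F. Brown, \emph{Mixed Tate motives over $\mathbb Z$}, Ann. of Math. 175 (2012).
\bibitem[CW]{CW} R. Campos, T. Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. 23 (2023).
\bibitem[CGP]{CGP} M. Chan, S. Galatius, S. Payne, \emph{Topology of moduli spaces of tropical curves with marked points}, in: Facets of Algebraic Geometry I, Cambridge Univ. Press, 2022.
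\bibitem[FNW]{FNW} M. Felder, F. Naef, T. Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. 29 (2023).
\bibitem[FTW]{FTW} B. Fresse, V. Turchin, T. Willwacher, \emph{On the rational homotopy type of embedding spaces of manifolds in $\R^n$}, arXiv:2008.08146.
\bibitem[GK]{GK} V. Ginzburg, M. Kapranov, \emph{Koszul duality for operads}, Duke Math. J. 76 (1994).
\bibitem[GW]{GW} T. Goodwillie, M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).
\bibitem[Hat]{Hat} A. Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983).
\bibitem[Hi]{Hi} V. Hinich, \emph{Descent of Deligne groupoids}, Internat. Math. Res. Notices (1997).
\bibitem[Kon]{Kon} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol. II, Birkh\"auser, 1994.
\bibitem[Koy]{Koy} R. Koytcheff, \emph{Graphing, homotopy groups of spheres, and spaces of long links and knots}, arXiv:2205.00635.
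\bibitem[KrRW]{KrRW} M. Krannich, O. Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$}, Invent. Math. (2026).
\bibitem[KT]{KT} G. Kuperberg, D. Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.
\bibitem[KRW]{KRW} A. Kupers, O. Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. 38 (2025).
\bibitem[Les]{Les} C. Lescop, \emph{Splitting formulae for the Kontsevich--Kuperberg--Thurston invariant of rational homology 3-spheres}, arXiv:math/0411431.
\bibitem[Pr]{Pr} N. Prigge, \emph{Characteristic classes of framed fibre bundles}, arXiv:2505.04428.
\bibitem[RW]{RW} O. Randal-Williams, \emph{Diffeomorphisms of discs}, Proc. Int. Cong. Math. 2022, Vol. 4, 2856--2878.
\bibitem[W1]{W1} T. Watanabe, \emph{On Kontsevich's characteristic classes for smooth 5- and 7-dimensional homology sphere bundles}, arXiv:math/0610292.
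\bibitem[W2]{W2} T. Watanabe, \emph{On Kontsevich's characteristic classes for higher-dimensional sphere bundles II: Higher classes}, J. Topol. 2 (2009); corrigendum, J. Topol. 15 (2022).
\bibitem[W3]{W3} T. Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448; addendum, arXiv:2109.01609.
\bibitem[Wi]{Wi} T. Willwacher, \emph{M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015).
\end{thebibliography}

\end{document}
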